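# A Potential Reduction Algorithm for Exact Minimum Cost Flow in Fewer than $\sqrt m$ Iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized interior point method that solves minimum cost flow exactly in $\widetilde O(m^{1/2-\delta})$ iterations, for an absolute constant $\delta>0$, with only polylogarithmic dependence on capacities and costs. An iteration takes amortized nearly linear work and polylogarithmic depth, so the algorithm has $\widetilde O(m^{3/2-\delta})$ work and $\widetilde O(m^{1/2-\delta})$ depth. Earlier methods that pass the square-root barrier depend polynomially on the capacities and finish with many augmenting paths. Our step bounds the congestion in one direction only. We compute it by means of an extension theorem: almost all one-sided constraints in an electrical network can be discarded, in such a way that any low-energy potential satisfying the remaining ones can be repaired to satisfy all of them up to a constant factor.

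## 1 Introduction

In the minimum cost flow problem we are given a directed graph with $n$ vertices and $m$ edges, with integer capacities, costs and demands of magnitude at most $W$. The goal is to meet the demands as cheaply as possible. Maximum flow and weighted bipartite matching are special cases.

Daitch and Spielman [DS08] solved the problem by an interior point method (IPM) with $\widetilde O(\sqrt m)$ iterations, each a Laplacian solve. Lee and Sidford [LS14] lowered the count to $\widetilde O(\sqrt n)$. Mądry [M13, M16] went below the square root for small capacities by changing the weights of the barrier. This line of work led to the $m^{4/3+o(1)}U^{1/3}$ time maximum flow algorithms of Kathuria [Kat20] and of Liu and Sidford (see [KLS20]), where $U$ is the largest capacity, and to an analogue for unit-capacity minimum cost flow [AMV20]. Kathuria closes by asking for an improvement with logarithmic dependence on $U$.

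The sequential running time has since been settled by other means. Dynamic data structures give almost linear time [CKL+22] and, very recently, nearly linear time [NL26]. The method of [CKL+22] takes $\Omega(m)$ cheap iterations. For general capacities the square-root bound on the number of iterations has remained.

That bound now governs the parallel complexity of the problem. Van den Brand, Gholizadeh, Jiang and de Vos [BGJV25] achieve $\widetilde O(m+n^{1.5})$ work and $\widetilde O(\sqrt n)$ depth, and pose a lower iteration count as an open problem. They also note that the small-capacity methods do not improve this depth, because of their final augmenting paths. The algebraic algorithm of Orlin and Stein [OS93] has polylogarithmic depth but $\widetilde O(m^{\omega+4})$ work, where $\omega$ is the matrix multiplication exponent. Depth below $\sqrt n$ with little work is known for reachability and shortest paths [Spe97, ABPS26].

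### 1.1 Our Contribution

**Theorem 1.1.** *There is an absolute constant $\delta>0$ such that minimum cost flow can be solved exactly, with high probability, in*
$$m^{3/2-\delta}\log^{O(1)}(mW)\ \text{ work}\qquad\text{and}\qquad m^{1/2-\delta}\log^{O(1)}(mW)\ \text{ depth}.$$
*The algorithm is an IPM with $m^{1/2-\delta}\log^{O(1)}(mW)$ iterations.*

On sparse graphs this improves both the work and the depth of [LS14, BGJV25] by polynomial factors. To our knowledge, no earlier algorithm for capacitated maximum flow on sparse graphs has subquadratic work and depth $n^{1/2-\Omega(1)}$. The theorem answers Kathuria's question for the iteration count.

The constant $\delta$ is very small and we do not compute it. In particular we do not reach the exponent $1/3$, and we do not improve on [BGJV25] for dense graphs.

Like [Kat20], we use potential reduction with a step stronger than Newton's. A slack may safely grow by any amount, so we only limit how far it shrinks. If a step with this one-sided bound may have $\ell_2$ norm $\tau$ instead of $1$, then duality gives a primal or a dual step that makes $\sqrt\tau$ times the usual progress.

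The difficulty is that the one-sided problem is itself a directed flow problem. Enforcing one constraint can cause the next to be violated, along a long chain. However, the IPM tolerates a solution of norm $\tau^{O(1)}$ instead of $\tau$. We show that with this freedom all but a polynomially small fraction of the constraints can be discarded in polylogarithmic depth (Theorem 4.2). After a constant number of rounds, the instance is small enough for [OS93].

Several ingredients are borrowed.

- The choice between a primal and a dual step goes back to Ye [Ye91], and the steep barrier to [PRT02].
- Random terminal sets and their congestion reduction come from [DGGP19, GLP21].
- Our coarse edges resemble the important edges of [AMV21].
- Lists of nearest vertices are used as in [Spe97].
- Comparing the walks from adjacent vertices through entropy is an idea from [BDKY15].

## 2 Preliminaries

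We use a randomized PRAM with unit-cost real arithmetic. The notation $\widetilde O$ hides factors $\log^{O(1)}(mW)$, every $O(1)$ in an exponent is absolute, and $m$ is assumed large. All randomized subroutines succeed with high probability in $m$. We write $t_+=\max(t,0)$.

**Networks and Potentials.** A *network* $G=(V,E,c)$ is a connected oriented multigraph with conductances $c_e$ between $(mW)^{-O(1)}$ and $(mW)^{O(1)}$. The *slope* of a potential $y\in\mathbb R^V$ on an edge $e=(u,v)$ with head $v$ is
$$(\nabla y)_e=\sqrt{c_e}\,\bigl(y(v)-y(u)\bigr).$$
We put $\|y\|=\|\nabla y\|_2$. The dual norm of a demand $d$ is $\|d\|_*=\min\{\|f\|_2:\nabla^\top f=d\}$, and the minimizer is the electrical flow. Let $Q$ be the orthogonal projection onto the image of $\nabla$.

We call $y$ **$\lambda$-feasible on $F\subseteq E$** if $\|y\|\le\lambda$ and $(\nabla y)_e\le1$ for all $e\in F$. No lower bound is imposed on the slopes.

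For $U\subseteq V$, let $G[U]$ be the induced network. Let $G^U$ be $G$ with $V\setminus U$ contracted to a vertex $*$. Potentials on $G^U$ are normalized to vanish at $*$ and are viewed as potentials on $G$. If $\chi\ge0$ has support $U$ and $\xi$ is a potential on $G[U]$, let $\chi\wedge\xi$ equal $\min(\chi,\xi)_+$ on $U$ and $0$ elsewhere. The following fact is checked edge by edge.

**Fact 2.1.** *Let $y$ be built from $y_1,\dots,y_k$ and constants by $\max$, $\min$ and $\wedge$. On each edge, the slope of $y$ lies in the convex hull of $0$ and the slopes of those $y_i$ that are defined there. In particular $\|y\|^2\le\sum_i\|y_i\|^2$.*

**Grounded Networks.** Fix a nonempty set $C\subseteq V$. Every potential splits orthogonally as $y=y^h+y^0$, where $y^h$ is harmonic off $C$ and $y^0$ vanishes on $C$. Let $Q_C$ be the projection onto the slopes of potentials that vanish on $C$.

Let $\mathcal G$ be the inverse of the Laplacian restricted to $V\setminus C$, extended by zero. For $v\notin C$, the ratio $h_v(u)=\mathcal G(u,v)/\mathcal G(v,v)$ is the probability that the random walk from $u$ visits $v$ before $C$. It decreases as $C$ grows, and its superlevel sets are connected. For $y$ vanishing on $C$ and any vector $\nu$, we have the standard relations
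$$\|\mathcal G(\cdot,v)\|^2=\mathcal G(v,v),\qquad \langle\nu,y\rangle^2\le\|y\|^2\,\nu^\top\mathcal G\nu,\qquad \mathcal G(u,v)\ge h_j(u)\,\mathcal G(j,v).\tag{2.1}$$

**Parallel Tools.** We use four known results.

**Theorem 2.2.** *Parts (a) and (b) take $\widetilde O(|E|)$ work, and all parts take $\widetilde O(1)$ depth.*

*(a) [PS14, SS11] Laplacian systems, grounded or not, can be solved to relative error $(mW)^{-k}$ for any constant $k$. All diagonal entries of $\mathcal G$ and of $Q-Q_C$ can be estimated within a factor $1.1$ by random projection.*

*(b) [SZ23, Section 7; SS11] For $V'\subseteq V$, one can find a network on $V'$ with $O(|V'|\log m)$ edges whose Laplacian lies between the Schur complement $\mathrm{Sc}(G,V')$ and $2\,\mathrm{Sc}(G,V')$.*

*(c) [OS93] A minimum cost flow instance with $k$ edges and integer data of magnitude $(mW)^{O(1)}$ can be solved in $\widetilde O(k^{O(1)})$ work. Optimal potentials follow by min-plus squaring in the residual graph.*

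*(d) [CM05] There is a random linear sketch with $\widetilde O(1/\varepsilon)$ rows from which all coordinates of a fixed vector $x\ge0$ that exceed $\varepsilon\|x\|_1$ can be listed, with additive error $\varepsilon\|x\|_1$, in $\widetilde O(1/\varepsilon)$ work.*

As usual we write linear solves as exact. Every use below tolerates the error in (a) after adjusting absolute constants. Harmonic extensions keep their boundary values exactly, and the error in a flow's demand is routed along a spanning tree.

**Small Instances.** The next three lemmas are proved in Appendix A. In the first two, $H$ is a network with $k$ edges, $F\subseteq E(H)$ and $\lambda\ge2$. Both take $\widetilde O((k\lambda)^{O(1)})$ work and $\widetilde O(1)$ depth.

**Lemma 2.3.** *Given bounds $\beta\in[1/k,1]^F$ and a demand with $\|d\|_*\le1$, we can find $y$, $f$, and $z\ge0$ supported on $F$, such that $\nabla^\top(z+f)=d$, $\nabla y\le\beta$ on $F$, $\|y\|\le3\lambda^2$, and*
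$$\langle\beta,z\rangle+\tfrac{\lambda^2}{2}\|f\|_2^2\le\langle d,y\rangle-\tfrac1{2\lambda^2}\|y\|^2+1 .$$

**Lemma 2.4.** *For vertices $u\ne v$, a routine $\mathrm{Pair}(H,F,u,v,\lambda)$ returns a potential $\varphi$ and a "core" $F^\circ\subseteq F$ with $|F^\circ|\le\lambda^6$. The potential $\varphi/4$ is $\lambda^2$-feasible on $F$. Every $y$ that is $\lambda$-feasible on $F^\circ$ satisfies*
$$y(u)-y(v)\le\varphi(u)-\varphi(v).$$
*In particular $\varphi(u)>\varphi(v)$.*

In a digraph with positive lengths, the *$N$-list* of a vertex $t$ consists of the $N$ vertices nearest from $t$, together with their distances. Ties are broken by index, and the list is shorter if fewer vertices are reachable.

**Lemma 2.5.** *Suppose $v$ is in the $N$-list of $t$ and $u$ lies on a shortest path from $t$ to $v$. Then $u$ is in the $N$-list of $t$, and $v$ is in the $N$-list of $u$. If $k$ vertices have outgoing edges, at most $\Delta$ each, then their $N$-lists can be computed in $\widetilde O(k(\Delta+N^2))$ work and $\widetilde O(1)$ depth.*

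## 3 Warm up: A $\sqrt m$ Iteration Algorithm

### 3.1 IPM Setup

We work with the problem $\min\{a^\top x:B^\top x=b,\ x\ge0\}$, where $B$ is the incidence matrix of a connected graph. A *feasible pair* consists of a feasible $x>0$ and a dual slack vector $s>0$ in $a+\operatorname{im}B$. The following standard reduction is proved in Appendix A. It changes $m$ by a constant factor, and we keep the name $m$.

**Lemma 3.1.** *Minimum cost flow reduces, in $\widetilde O(m)$ work and $\widetilde O(1)$ depth, to $O(\log m)$ instances of the following task. Given a feasible pair with $\mu_0\le x_es_e\le2\mu_0$, where $\mu_0=(mW)^{O(1)}$, reduce $x^\top s$ to a prescribed value $(mW)^{-O(1)}$.*

*In these instances, any feasible pair with $x^\top s\le5m\mu_0$ and all $x_es_e\ge(mW)^{-O(1)}$ has all $s_e$ between $(mW)^{-O(1)}$ and $(mW)^{O(1)}$.*

Let $p=\lceil\log_2m\rceil$. For a parameter $\mu$, initially $\mu_0$, define
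$$w_e=\frac{x_es_e}{\mu},\qquad q_e=w_e^{-p},\qquad \Phi=\sum_e\Bigl(w_e+\frac{q_e}{p}\Bigr).$$
If $\Phi\le4m$, the algorithm replaces $\mu$ by $4\mu/5$. Otherwise it takes a step that decreases $\Phi$. Thus $\Phi\le5m$ throughout, which gives $w_e\ge1/4$ and $x^\top s\le5m\mu$. If every step decreases $\Phi$ by $\Delta$, then $\widetilde O(m/\Delta)$ steps suffice.

Increasing $w_e$ increases $\Phi$ by at most the same amount. By Taylor's theorem, replacing $w_e$ by $w_e(1+u)$ with $u\ge-1/(2p)$ changes $\Phi$ by at most
$$(w_e-q_e)u+2p\,q_eu^2.\tag{3.1}$$

We use the network with conductances $c_e=s_e^{-2}$. A *dual step* along a potential $y$ multiplies $s_e$, and hence $w_e$, by $1-\eta(\nabla y)_e$. A *primal step* changes $x$ so that $w$ moves by a vector in $\ker\nabla^\top$. Both preserve the linear constraints.

For $S\subseteq E$, let $g_e=w_e-q_e$ off $S$ and $g_e=0$ on $S$. Put $D=\sum_eg_e^2/w_e$. Separating the cases $w_e\ge1$ and $w_e<1$ gives
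$$(w_e-q_e)^2/w_e\ \ge\ \max\bigl(w_e+q_e-3,\ (q_e-1)_+^2\bigr).\tag{3.2}$$

**Lemma 3.2.** *Suppose $\nabla^\top(g-z-f)=0$, where $z\ge0$ and $\|f\|_2\le\Xi$ with $\Xi\ge1$. Let $\bar q=\max_{e\notin S}q_e$ and $\eta=1/(64p\max(\Xi,\bar q))$. The primal step $w\leftarrow w-\eta(g-z-f)$ decreases $\Phi$ by at least*
$$\eta\Bigl(\tfrac34D-(\sqrt m+5\|q\|_2)\,\Xi-\|z\|_1\Bigr).$$

*Proof.* First omit $z$. The relative changes $u_e=-\eta(g_e-f_e)/w_e$ are at least $-\eta-4\eta\Xi\ge-1/(2p)$. The linear terms in (3.1) sum to at most $-\eta D+\eta(\sqrt m+4\|q\|_2)\Xi$. The quadratic terms sum to at most
$$4p\eta^2\bigl(4\bar qD+16\|q\|_2\Xi^2\bigr)\le\eta D/4+\eta\|q\|_2\Xi .$$
Adding $\eta z$ then costs at most $\eta\|z\|_1$. ∎

**Lemma 3.3.** *If $\Phi>4m$, one Laplacian solve gives a step that decreases $\Phi$ by $\Omega(\rho/p)$, where $\rho=\max(\sqrt m,\|q\|_2)$.*

*Proof.* Take $S=\emptyset$. By (3.2), $D\ge m$ and $D\ge(\|q\|_2-\sqrt m)_+^2$. Hence $D\ge\rho^2/4$.

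If $\|Qg\|_2\ge\rho/100$, take the dual step with $\nabla y=Qg/\|Qg\|_2$ and $\eta=1/(400p)$. By (3.1) the decrease is at least $\eta\rho/200$. Otherwise apply Lemma 3.2 with $z=0$, $f=Qg$ and $\Xi=\rho/100$. The decrease is at least $\eta D/2=\Omega(\rho/p)$. ∎

This recovers the bound of $\widetilde O(\sqrt m)$ iterations.

## 4 Improved $m^{1/2-\delta}$ Iteration Algorithm

### 4.1 The One-Sided Step

**Theorem 4.1.** *There are absolute constants $\delta>0$ and $A\ge1$, and a parameter $\Lambda$ with $\tau:=m^{2\delta}\le\Lambda\le m^{1/100}$, for which the following holds.*

*A network $G^0$ with $m$ edges can be preprocessed in $\widetilde O(m^{21/20})$ work and $\widetilde O(m^{1/20})$ depth. Afterwards, let $G$ be a network on the same graph whose conductances are within a factor $4$ of those of $G^0$ on all but $m^{1/5}$ edges. Given a demand with $\|d\|_*\le1$ and a set $S$ of at most $\Lambda^6$ edges, we can find one of the following in $\widetilde O(m)$ work and $\widetilde O(1)$ depth:*

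- *(P) a potential $y$ with $\langle d,y\rangle\ge1$, $\ \nabla y\le A$, $\ \|y\|\le\Lambda$ and $\sum_{e\in S}((\nabla y)_e)_+^2\le A^2$;*
- *(F) a vector $z\ge0$ with $\|z\|_1\le A(1+|S|)$ and $\|d-\nabla^\top z\|_*\le A/\tau$.*

*Proof of Theorem 1.1.* Let $\Gamma=\sqrt{m\tau}/\log m$. We show that each step can decrease $\Phi$ by $\Omega(\Gamma/p)$. Lemma 3.3 does this if $\|q\|_2\ge\Gamma/(10A)$, so assume otherwise.

Let $S=\{e:q_e>\Gamma/\Lambda^3\}$. Then $|S|\le\Lambda^6$, $w_e<1$ on $S$, and $\sum_S(w_e+q_e)=o(m)$. So (3.2) gives $D\ge m/2$.

Put $d=\nabla^\top g/\Gamma$. If $\|d\|_*>1$, the potential with $\nabla y=Qg/\|Qg\|_2$ satisfies (P). Otherwise apply Theorem 4.1.

In case (P), take the dual step with $\eta=1/(2pA)$. By (3.1), the edges outside $S$ change $\Phi$ by at most
$$-\eta\Gamma+2p\eta^2(\Gamma/\Lambda^3)\Lambda^2=-(1-o(1))\eta\Gamma .$$
An edge of $S$ with relative change $u$ contributes at most $u$ if $u\ge0$, and at most $2q_e|u|$ if $u<0$. So $S$ contributes at most $\eta\Lambda^4+2\eta A\|q\|_2\le\eta\Gamma/4$. The decrease is $\Omega(\Gamma/p)$.

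In case (F), apply Lemma 3.2 to $\Gamma z$ and the electrical flow $f$ of $\Gamma(d-\nabla^\top z)$, with $\Xi=A\Gamma/\tau\ge\bar q$. Both $(\sqrt m+5\|q\|_2)\Xi=O(\Gamma^2/\tau)$ and $\Gamma\|z\|_1$ are $o(m)$. The decrease is $\Omega(m\tau/(p\Gamma))$, which is again $\Omega(\Gamma/p)$.

Hence there are $\widetilde O(m/\Gamma)=\widetilde O(m^{1/2-\delta})$ steps. Each changes $\log s$ by at most $2\Lambda$ in $\ell_2$. During $m^{1/20}$ steps, therefore, only $O(m^{1/10}\Lambda^2)\le m^{1/5}$ slacks move by more than a factor $2$. We repeat the preprocessing every $m^{1/20}$ steps, which costs $\widetilde O(m)$ work and $\widetilde O(1)$ depth per step on average. ∎

### 4.2 Discarding Constraints

The main technical result is the following extension theorem.

**Theorem 4.2.** *Let $m^{\Omega(1)}\le\lambda\le K\le M\le m$. Let $G$ have $M$ edges, and let $F\subseteq E$ and $T\subseteq V$. In $\widetilde O(MK^{O(1)})$ work and $\widetilde O(1)$ depth we can find $C\supseteq T$ and $F'\subseteq F$ with*
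$$|C|+|F'|\le\lambda^{O(1)}\bigl(|T|+M/K\bigr)$$
*that satisfy (a) and (b).*

*(a) $\|Q_Cg\|_\infty\le O(K\log m)\|g\|_\infty$ for all $g$.*

*(b) Given $y$ that is $\lambda$-feasible on $F'$, we can find $y'$ with $y'=y$ on $C$, $\ \nabla y'\le O(1)$ on $F$, and $\|y'\|\le\lambda^{O(1)}$. This takes $\widetilde O(M+K^{O(1)})$ work and $\widetilde O(1)$ depth.*

*(c) Suppose also that $M=m$, $F=E$, $|T|\le K^5$, and $K\le m^{\varepsilon_0}$ for a small absolute $\varepsilon_0>0$. After a network $G^0$ is preprocessed in $\widetilde O(mK^{O(1)})$ work and $\widetilde O(K^{O(1)})$ depth, the work drops to $\widetilde O(m)$ for every $G$ that differs from $G^0$ in at most $m^{1/5}$ conductances.*

The bound on $\|y'\|$ does not depend on $K$, and this is what allows the theorem to be iterated.

*Proof of Theorem 4.1.* Reset every conductance that is within a factor $4$ of its value in $G^0$ to that value, and halve $d$. This affects only constant factors.

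We solve the problem recursively, requiring $\nabla y\le A$ only on a set $F\supseteq S$ and requiring $z$ to be supported on $F$. Initially $F=E$. The first level uses Theorem 4.2(c) with $K=K_1=m^{\varepsilon}$. Later levels use the version without preprocessing, with $K=K_2=m^{\varepsilon^2}$. Here $\varepsilon>0$ is a small absolute constant.

*Base case.* If $M\le K_2^5$, apply Lemma 2.3 with $\lambda=\tau$, with $\beta=1/|S|$ on $S$ and $\beta=1$ on $F\setminus S$. If $\langle d,y\rangle\ge1$, we have (P) with norm at most $3\tau^2$. Otherwise $\langle\beta,z\rangle+\tau^2\|f\|_2^2/2\le2$, which gives (F).

*Recursive case.* Suppose the next level achieves the constant $A'$ and the norm bound $\lambda\ge\tau$. Let $g$ be the electrical flow of $d$. Let $T$ consist of the endpoints of $S$ and of the at most $K^4$ edges with $|g_e|>K^{-2}$. Apply Theorem 4.2 and add $S$ to $F'$. Let $\lambda'=\lambda^{O(1)}\ge\lambda$ be $A'$ times the norm bound in (b).

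Put $r=Q_Cg$. Since $Q_C$ annihilates the edges inside $C$, part (a) gives $\|r\|_\infty=O(\log m/K)$.

If $\|r\|_2\ge1/(2\lambda')$, return the potential with $\nabla y=r/\|r\|_2^2$. It has $\langle d,y\rangle=1$, norm at most $2\lambda'$, and slope $0$ on $S$. All its slopes are $O(\lambda'^2\log m/K)$, which is at most $1$ for the parameters below.

Otherwise let $d'=\nabla^\top(g-r)$. This demand is supported on $C$, and it satisfies $\|d'\|_*\le1$ and $\|d-d'\|_*<1/(2\lambda')$. Let $V'$ consist of $C$ and the endpoints of $F'$. Let $H$ be the network of Theorem 2.2(b) together with the edges $F'$. Its Laplacian lies between $\mathrm{Sc}(G,V')$ and $3\,\mathrm{Sc}(G,V')$. Recurse on $(H,F',d')$.

- If the answer is a vector $z$, return it. In $G$ we have $\|d-\nabla^\top z\|_*\le(1+\sqrt3A')/\tau$.
- If the answer is a potential $y$, extend it harmonically to $G$, which does not increase its norm. Apply (b) to $y/A'$ and multiply the result by $A'$ to get $y'$. Then $\langle d,y'\rangle\ge\langle d',y\rangle-\|d-d'\|_*\lambda'\ge1/2$, and the slopes on $S$ are unchanged. Return $2y'$.

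*Parameters.* Suppose that $|S|\le K_2$ and that every factor $\lambda^{O(1)}$ above is at most $K_2^{1/4}$. Then each level divides the number of edges by at least $\sqrt K$, so there are at most $L=\lceil2/\varepsilon^2\rceil$ levels. For small $\varepsilon$, the later levels cost $\widetilde O(mK_2^{O(1)}/\sqrt{K_1})=\widetilde O(m)$ work, and the preprocessing meets the stated bounds.

Each level multiplies $A'$ by a constant and raises the norm bound to a constant power. Fix these bounds in advance for $L$ levels, starting from $3\tau^2$. This gives $A=2^{O(L)}$ and $\Lambda=\tau^{2^{O(L)}}$. A sufficiently small $\delta$ now ensures both suppositions, as well as $\Lambda\le m^{1/100}$. ∎

The rest of this section proves Theorem 4.2. Since $\lambda\ge m^{\Omega(1)}$, powers of $\lambda$ absorb constants and powers of $\log m$.

### 4.3 The Ground Set and the Coarse Edges

Let $\deg u$ be the number of edges at $u$. The next lemma is proved in Appendix A.

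**Lemma 4.3.** *In $\widetilde O(M)$ work and $\widetilde O(1)$ depth we can find $C\supseteq T$ with $|C|\le|T|+O(M\log m/K)$ such that, for all $u,v\notin C$,*
$$\sum_{u'}\deg(u')\,h_v(u')\le K^2,\qquad \sum_{v'}h_{v'}(u)=O(K\log m).\tag{4.1}$$
*The first bound implies Theorem 4.2(a). For any $\alpha\ge K^{-O(1)}$, we can find for all $v\notin C$ a connected set between $\{h_v\ge\alpha\}$ and $\{h_v\ge\alpha/2\}$, in total work $\widetilde O(MK^{O(1)})$ and depth $\widetilde O(1)$.*

The set for $\alpha=\lambda^{-17}$ is the *region* $R_v$. We also use a *wide region* $R_v^+$, for a smaller $\alpha=K^{-O(1)}$ fixed in the proof of Lemma 4.5. Both avoid $C$, and by (4.1) both touch only $K^{O(1)}$ edges.

Let $\pi_e=(Q-Q_C)_{ee}$. This is the largest value of $(\nabla y)_e^2$ over potentials of norm $1$ that are harmonic off $C$, and $\sum_e\pi_e\le|C|$. Using Theorem 2.2(a), choose a set of *coarse* edges in $F$. It contains every edge of $F$ with $\pi_e>\lambda^{-2}/4$, and only edges with $\pi_e\ge\lambda^{-2}/8$. There are $O(\lambda^2|C|)$ coarse edges. The other edges of $F$ are *fine*.

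A *terminal* is an endpoint $t\notin C$ of a coarse edge. Its *tolerance* $\theta_t$ is the least value of $c_e^{-1/2}$ over the coarse edges $e$ at $t$.

Let $\nu_u$ be the distribution of the first vertex of $C$ hit by the walk from $u$. For $e=(u,v)$, let $\sigma_e$ be the total variation distance between $\nu_u$ and $\nu_v$. The electrical potential $y$ of the demand $1_v-1_u$ has oscillation at most $1/c_e$. Hence
$$\pi_e=c_e\bigl(y^h(v)-y^h(u)\bigr)=c_e\langle\nu_v-\nu_u,\,y\rangle\le\sigma_e .$$
The repair will use only the following two properties:
$$\pi_e\le\lambda^{-2}\ \text{ on fine edges},\qquad \sigma_e\ge\lambda^{-2}/8\ \text{ on coarse edges}.\tag{4.2}$$

**Lemma 4.4.** *If $\psi$ vanishes on $C$, then at most $O(\lambda^4\log m)\|\psi\|^2$ terminals $t$ have $|\psi(t)|>\theta_t$.*

*Proof.* Let $\mathcal H(v)$ be one plus the entropy of $\nu_v$, so that $1\le\mathcal H\le O(\log m)$. For $v\notin C$, the distribution $\nu_v$ is the weighted average of its neighbors' distributions. By Pinsker's inequality,
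$$\sum_{e=\{u,v\}}c_e\bigl(\mathcal H(v)-\mathcal H(u)\bigr)=\sum_{e=\{u,v\}}c_e\,\mathrm{KL}(\nu_u\,\|\,\nu_v)\ge2\sum_{e\ni v}c_e\sigma_e^2 .$$
On every edge, the AM-GM inequality gives
$$(\psi(v)-\psi(u))^2\ge\Bigl(\frac{\psi(v)^2}{\mathcal H(v)}-\frac{\psi(u)^2}{\mathcal H(u)}\Bigr)\bigl(\mathcal H(v)-\mathcal H(u)\bigr).$$
Multiplying by $c_e$ and summing over the edges, we obtain
$$\|\psi\|^2\ge\sum_{v\notin C}\frac{2\psi(v)^2}{\mathcal H(v)}\sum_{e\ni v}c_e\sigma_e^2 .$$
By (4.2), a terminal with $|\psi(t)|>\theta_t$ contributes $\Omega(\lambda^{-4}/\log m)$ to the right side. ∎

### 4.4 Bumps

We next determine how far a single vertex can be raised while respecting the fine edges. Define a digraph $\mathcal D$ on $V$, whose edges we call *links*. Vertices of $C$ have no outgoing links. A vertex $v\notin C$ has two kinds:

- For each fine edge $e=(u,v)$, there is a link $v\to u$ of length $c_e^{-1/2}$.
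- For each $v'\in R_v\setminus\{v\}$, there is a link $v\to v'$ of length $\varphi_{vv'}(v)-\varphi_{vv'}(v')$. Here $\varphi_{vv'}$ is returned by $\mathrm{Pair}$ for $v,v'$ on $G[R_v]$ and its fine edges, with parameter $\lambda^2$. We set $\varphi_{vv}=0$.

If $y$ is $\lambda^2$-feasible on the fine edges touching $R_v$, then along any link out of $v$ it drops by at most the length of the link.

Put $N=\lceil K^{11}\rceil$. The next lemma allows a set $O$ of at most $N$ vertices outside $C$, called *stops*. An edge is *exempt* if it touches the region of a stop. Until Section 4.6 we take $O=\emptyset$.

**Lemma 4.5.** *Let $t\notin C$ lie in no region of a stop. Let $\mathcal B$ be its $N$-list in $\mathcal D$ with the links out of $O$ deleted, and let $Y$ be the union of the regions $R_v$ for $v\in\mathcal B\setminus(C\cup O)$. From $\mathcal B$ we can compute the following in $\widetilde O(K^{O(1)})$ work and $\widetilde O(1)$ depth.*

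1. *A "bump" $\phi_t\ge0$ with $\|\phi_t\|\le\lambda^{O(1)}$, whose support $U_t\subseteq Y$ is connected and contains $t$. Its slope is at most $256$ on every fine edge that is not exempt.*
2. *A set $F_t$ of at most $\lambda^6$ fine edges touching $Y$, such that $y(t)\le\phi_t(t)$ for every $y$ that vanishes on $C$ and is $\lambda$-feasible on $F_t$.*

*Proof.* Let $F_Y$ be the set of fine edges touching $Y$. Write $\operatorname{dist}$ for distance in $\mathcal D$ with the links out of $O$ deleted.

**Step 1: an upper bound on $y(t)$.** Let $X_0$ consist of $t$ and the endpoints of $F_Y$ outside $C$. We have $|X_0|\le K^{O(1)}$, so the threshold for wide regions can be fixed in advance to be at most $1/(2|X_0|)$. Let $U=\bigcup_{v\in X_0}R_v^+$. Run $\mathrm{Pair}(G^U,F_Y,t,*,\lambda)$ to get a potential $\varphi$ and the core $F_t$. Put $r=\varphi(t)/8>0$.

We claim that every $y$ as in item 2 has $y(t)\le16r$. Assume $y(t)>0$. Truncate $y$ to the interval $[0,y(t)]$, and then make it harmonic off $X_0\cup C$. Both operations preserve feasibility on $F_t$. The result is at most $y(t)\sum_{v\in X_0}h_v$, so it is at most $y(t)/2$ outside $U$. Now subtract $y(t)/2$ and take the positive part. This gives a feasible potential on $G^U$, so $y(t)/2\le\varphi(t)$, as claimed.

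Applying the claim to $\mathcal G(\cdot,t)/\sqrt{\mathcal G(t,t)}$, which has norm $1$, gives $\sqrt{\mathcal G(t,t)}\le16r$. It remains to build a bump of height $16r$.

**Step 2: few sets cover the ball of radius $r$.** Let $\mathcal B'=\{v\in\mathcal B:\operatorname{dist}(t,v)\le r\}$. Shortest paths to $\mathcal B'$ stay in $\mathcal B$. So every $y$ that is $\lambda^2$-feasible on $F_Y$ satisfies $y(t)-y(v)\le r$ for $v\in\mathcal B'$.

Apply this first to $y^*=\varphi/4$, which has $y^*(t)=2r$. We get $y^*\ge r$ on $\mathcal B'$, so $\mathcal B'$ avoids $C$. Apply it next to $-\mathcal G(\cdot,v)/\sqrt{\mathcal G(v,v)}$. We get $\sqrt{\mathcal G(v,v)}\le r+\sqrt{\mathcal G(t,t)}$. With $\gamma=1/(2\lambda^4)$, these bounds and (2.1) give
$$2\gamma r^2\le\mathcal G(v,v)\le289r^2\qquad\text{for }v\in\mathcal B'.$$

Let $J\subseteq\mathcal B'$ be a maximal set with $\mathcal G(j,j')<\gamma r^2$ for all distinct $j,j'\in J$. Apply (2.1) to $y^*$ and the uniform distribution on $J$:
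$$r^2\le\lambda^4\bigl(289r^2/|J|+\gamma r^2\bigr).$$
Hence $|J|\le578\lambda^4$. By maximality, every $v\in\mathcal B'$ has $\mathcal G(j,v)\ge\gamma r^2$ for some $j\in J$.

For $j\in J$, define the cutoff
$$\chi_j=\min\Bigl(r,\ \frac{2\,\mathcal G(\cdot,j)}{\gamma r}-r\Bigr)_+,\qquad\text{with support}\quad V_j=\{\mathcal G(\cdot,j)>\gamma r^2/2\}.$$
Then $\|\chi_j\|\le34/\gamma$, and every $v\in\mathcal B'$ has $\chi_j(v)=r$ for some $j$.

On $V_j$ we have $h_j>\gamma/578$, so (4.1) gives $|\mathcal B'|\le578K^2|J|/\gamma<N$. Therefore $\mathcal B'$ contains *all* vertices within distance $r$ of $t$.

**Step 3: few edges are steep.** Call a fine edge $e$ *steep* if $|(\nabla\chi_j)_e|>1$ for some $j\in J$. Let $X$ consist of $t$ and the endpoints of the steep edges. The norm bounds give $|X|\le\lambda^{O(1)}$. We claim that
$$v\in(X\cup J)\cap V_j\quad\Longrightarrow\quad V_j\subseteq R_v.\tag{4.3}$$

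Suppose $e$ is steep for $j'$. Since $\chi_{j'}$ takes values in $[0,r]$, we have $\sqrt{c_e}>1/r$. Also $|(\nabla\mathcal G(\cdot,j'))_e|>\gamma r/2$. So $e$ carries more than $\gamma/2$ units of the unit electrical current from $j'$ to $C$.

Decompose this acyclic current into paths. For an endpoint $v\notin C$ of $e$, keep the paths through $v$, from $v$ onward. They form a flow from $v$ to $C$ of value at least $\gamma/2$ and energy at most $\mathcal G(j',j')$. By Thomson's principle, $\mathcal G(v,v)\le1156r^2/\gamma^2$. The same bound holds for $v\in J\cup\{t\}$ by Step 2.

Now let $v$ be as in (4.3) and let $u\in V_j$. By (2.1),
$$h_v(u)\ge\frac{\mathcal G(u,j)\,\mathcal G(j,v)}{\mathcal G(j,j)\,\mathcal G(v,v)}=\Omega(\gamma^4)\ge\lambda^{-17}.$$
This proves (4.3).

**Step 4: gluing.** Let $y_0(v)=(r-\operatorname{dist}(t,v))_+$. Call $j\in J$ *good* if $(X\cup J)\cap V_j$ contains no stop. If $j$ is not good, then $V_j$ lies in the region of a stop, by (4.3). If $j$ is good, then $V_j\subseteq R_j\subseteq Y$, and for distinct $v,v'\in X\cap V_j$ the link $v\to v'$ is present. In that case
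$$y_0(v)-y_0(v')\le\varphi_{vv'}(v)-\varphi_{vv'}(v').\tag{4.4}$$

For good $j$, define a potential on $G[V_j]$ by
$$\xi_j=\max_{v\in X\cap V_j}\ \min_{v'\in X\cap V_j}\ \bigl(y_0(v)+\varphi_{vv'}-\varphi_{vv'}(v)\bigr),$$
with $\xi_j=0$ if $X\cap V_j$ is empty. This is well defined by (4.3). At a vertex $u\in X\cap V_j$, every term of the maximum is at most $y_0(u)$ by (4.4), and the term $v=u$ equals $y_0(u)$. So $\xi_j=y_0$ on $X\cap V_j$.

Let $\zeta=\max_{j\text{ good}}(\chi_j\wedge\xi_j)$. We check that $\zeta(v)=y_0(v)$ for every $v\in X$ outside the regions of stops. The inequality $\zeta(v)\le y_0(v)$ is immediate. If $y_0(v)>0$, then $v\in\mathcal B'$, so $\chi_j(v)=r$ for some $j$. This $j$ must be good, and equality follows. In particular $\zeta(t)=r$.

By Fact 2.1, $\|\zeta\|\le\lambda^{O(1)}$, and $\zeta$ has slope at most $4$ on every fine edge that is not steep. Let $e=(u,v)$ be steep and not exempt. Then $\zeta=y_0$ at both ends. Either $y_0(v)=0$ or the link $v\to u$ of length $c_e^{-1/2}$ is present. In both cases the slope is at most $1$.

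**Step 5: computing a bump.** Steps 2 to 4 serve only to show that $\zeta$ exists. The potential $\zeta/4$ is supported in $Y$ and is $\bar\lambda$-feasible on the non-exempt edges of $F_Y$, for a value $\bar\lambda=\lambda^{O(1)}$ known in advance. Run $\mathrm{Pair}$ for $t,*$ on $G^Y$ and those edges, with parameter $\bar\lambda$. It returns $\varphi'$ with $\varphi'(t)\ge r/4$. Let $\phi_t$ equal $64\varphi'_+$ on the component of $t$ in its support, and $0$ elsewhere. Then item 1 holds, and $\phi_t(t)\ge16r$ gives item 2. ∎

### 4.5 Repairing a Potential

*Proof of Theorem 4.2(a) and (b).* Part (a) is contained in Lemma 4.3. Compute $\mathcal D$, all $N$-lists, and a bump for every terminal $t$. Let $T_t$ be the set of terminals $t'\ne t$ with $\phi_t(t')>\theta_{t'}$. Lemma 4.4 gives $|T_t|\le\lambda^{O(1)}$.

For each $t'\in T_t$, run $\mathrm{Pair}$ for $t,t'$ on $G[U_t]$ and its fine edges, with parameter $\lambda$. Call the result $\phi_{tt'}$ and its core $F_{tt'}$. Repeat the whole construction with all edges reversed. Let $F'$ consist of the coarse edges and all the sets $F_t$ and $F_{tt'}$. The size, work and depth are as claimed.

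Now let $y=y^h+y^0$ be $\lambda$-feasible on $F'$. By (4.2), $|\nabla y^h|\le1$ on fine edges. So $y^0/2$ is $\lambda$-feasible on every core, and therefore
$$y^0(t)\le2\phi_t(t),\qquad y^0(t)-y^0(t')\le2\phi_{tt'}(t)-2\phi_{tt'}(t').\tag{4.5}$$

Call a terminal $t$ *active* if $y^0(t)>\theta_t$. There are $\lambda^{O(1)}$ active terminals, by Lemma 4.4. For each of them define
$$\psi_t=2\phi_t\ \wedge\ \min\Bigl(y^0(t),\ \min_{t'\in T_t}\bigl(y^0(t)+2\phi_{tt'}-2\phi_{tt'}(t)\bigr)\Bigr).$$
By (4.5),
$$\psi_t(t)=y^0(t),\qquad \psi_t(t')\le y^0(t')_+\quad\text{for }t'\in T_t.\tag{4.6}$$
At every other terminal $t'$ we have $\psi_t(t')\le2\theta_{t'}$.

Let $\psi^+$ be the maximum of $0$ and all these $\psi_t$. It vanishes on $C$, and at each terminal $t'$ it is within $2\theta_{t'}$ of $y^0(t')_+$. By Fact 2.1, it has norm $\lambda^{O(1)}$ and slope at most $512$ on fine edges. Build $\psi^-$ from $-y^0$ in the same way in the reversed network, and put
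$$y'=y^h+\psi^+-\psi^- .$$
Then $y'=y$ on $C$, $\|y'\|\le\lambda^{O(1)}$, and $y'$ has slope $O(1)$ on fine edges. At each terminal $t$ we have $|y'(t)-y(t)|\le4\theta_t$. Since $y$ has slope at most $1$ on the coarse edges, $y'$ has slope at most $9$ on them. ∎

### 4.6 Reusing the Construction

The work overhead $K^{O(1)}$ exceeds the saving in iterations, so at the first level we share it among many iterations. The obstacle is that one changed edge might affect most of the $N$-lists. Stops prevent this.

*Proof of Theorem 4.2(c).* We describe one orientation; the other is handled in the same way.

**Preprocessing.** In $G^0$, with $T=\emptyset$, compute the ground set $C^0$, the regions, the coarse edges and the links. From every $v\notin C^0$, run $N$ steps of Dijkstra's algorithm on the links, with all searches in lockstep. If a vertex outside $C^0$ is selected by more than $\sqrt m$ searches in one step, it becomes a stop for those searches, and they do not scan its links.

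The search from $v$ thus finds the $N$-list of $v$ with the links out of its own stops deleted. Let $Y_v$ be the union of the regions of the vertices it scans, which include $v$. There are at most $\sqrt m\,K^{O(1)}$ stops in total. Each vertex is scanned by at most $N\sqrt m$ searches, and by (4.1) each vertex lies in $K^{O(1)}$ regions. So each vertex lies in at most $\sqrt m\,K^{O(1)}$ of the sets $Y_v$.

For each terminal $t$ outside the regions of all stops, apply Lemma 4.5 with the stops of its search. Call a fine edge *bad for $t$* if $\phi_t$ has slope above $256$ on it. Bad edges are exempt, their heads lie in $U_t$, and there are at most $\|\phi_t\|^2$ of them. Add their heads to $T_t$, and compute $\phi_{tt'}$ and $F_{tt'}$ as before.

**The new ground set and coarse edges.** Given $G$ and $T$, let $C$ consist of $C^0$, $T$, and the endpoints of the changed edges. A walk uses no changed edge before it hits $C$. So every $h_v$ can only decrease, and (4.1) and part (a) persist. Remove $C$ from each region and wide region, keeping the component of its center. These sets still contain the required superlevel sets and touch $K^{O(1)}$ edges, which is all that Lemma 4.5 uses.

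Keep the old coarse edges. Their values $\sigma_e$ can only increase, because the old hitting distributions arise from the new ones by applying a common Markov kernel. Add as *new* coarse edges all other edges with $\pi_e>\lambda^{-2}$, and only edges with $\pi_e\ge\lambda^{-2}/2$. Then (4.2) holds.

To count the new edges, consider the potentials that are harmonic off $C^0$ in $G^0$ and constant across every changed edge. They have the same slopes in $G$ and $G^0$. Among the potentials harmonic off $C$ in $G$, they form a subspace of codimension $k\le|C\setminus C^0|+m^{1/5}$. Extending an orthonormal basis of this subspace shows that the increases of the $\pi_e$ sum to at most $k$. Each new coarse edge has increased by at least $\lambda^{-2}/4$, so there are at most $4\lambda^2k$ of them.

**Special vertices.** Call a vertex *dirty* if it lies in $C\setminus C^0$ or is an endpoint of a new coarse edge. Call $v\notin C$ *special* if $Y_v$ contains a dirty vertex, or if $v$ is an endpoint of an edge touching the region of any stop. There are at most $m^{7/10}K^{O(1)}$ special vertices.

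Let $t$ be a terminal that is not special. No edge touching $Y_t$ has changed or become coarse, and the terminals in $Y_t$ and their tolerances are as before. Moreover, a potential that vanishes on $C$ has the same slopes in $G$ and $G^0$. So all the stored data of $t$ remain valid.

For every special vertex, terminal or not, we compute the data of Section 4.5 afresh with $O=\emptyset$. This needs its $N$-list in the current digraph $\mathcal D$. Outside $C$, only special vertices have changed links, and we recompute these.

Form a digraph $\mathcal D'$ in which only special vertices have outgoing links. It keeps each link $u\to v$ with $u$ special. If $v\notin C$ is not special, it also has a link from $u$ to each member of the stored list of $v$. The length of this link is the length of $u\to v$ plus the stored distance. The search from such a $v$ scanned only unchanged links, so distances in $\mathcal D'$ are at least those in $\mathcal D$.

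We claim that they are equal from a special vertex $u$ to any $v'$ in its $N$-list. We use induction on the distance. Let $u\to v$ be the first link of a shortest path to $v'$. If $v=v'$ we are done, and if $v$ is special we use Lemma 2.5 and induction.

Otherwise, let $v''$ be the first stop of $v$'s search on the rest of the path, or $v'$ if there is none. By Lemma 2.5, $v''$ is in the $N$-list of $v$ in $\mathcal D$. Deleting the links out of the stops preserves its distance from $v$ and decreases no other distance. So $v''$ is in the stored list of $v$, with its true distance. If $v''\ne v'$, then $v''$ is a stop outside $C$, hence special, and induction applies.

Thus Lemma 2.5, run on $\mathcal D'$, gives the required lists. Let $F'$ consist of the coarse edges and the cores of all terminals and special vertices. For small $\varepsilon_0$, its size is $\lambda^{O(1)}m/K$ and the work is $\widetilde O(m+m^{7/10}K^{O(1)})=\widetilde O(m)$. Here the stored cores are collected by keeping, for each edge, a count of the cores that contain it.

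**Repair.** Proceed as in Section 4.5, with one addition. For each active terminal $t$ that is not special, also make active each head $v$ of a bad edge for $t$ with $y^0(v)>0$. Such a vertex $v$ is special, so $\psi_v$ is defined and has no bad edges. There are still $\lambda^{O(1)}$ active vertices.

It remains to check the slope of $\psi^+$ on a fine edge $e=(u,v)$ with $\psi^+(v)>0$. Let $\psi_t$ attain the maximum at $v$. If $e$ is bad for $t$, then (4.6) gives $\psi_t(v)\le y^0(v)=\psi_v(v)$, so $\psi_v$ attains the maximum too. In either case, the maximum at $v$ is attained by a potential with slope at most $512$ on $e$. Hence $\psi^+$ has slope at most $512$ on $e$. The rest of the proof of (b) is unchanged.

The random events in the preprocessing concern only $G^0$, and each query uses fresh randomness. The guarantees therefore hold for adaptively chosen queries. ∎

## 5 Conclusion

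We showed that minimum cost flow with general capacities and costs can be solved in polynomially fewer than $\sqrt m$ iterations of amortized nearly linear work and polylogarithmic depth. Our exponent is small mainly because each level of the recursion raises the norm of the potential to a constant power. A repair that loses less would directly improve $\delta$, and it is natural to ask whether $m^{1/3+o(1)}$ iterations are possible. It also remains open to obtain depth $n^{1/2-\Omega(1)}$ with comparable work on dense graphs, and to reduce the total work to nearly linear.

## A Missing Proofs

*Proof of Lemma 2.3.* Let $\kappa$ be the maximum of the tangent lines to $\lambda^2t^2/2$ at the multiples of $1/\lceil k\lambda\rceil$ in $[-1,1]$. Minimize $\langle\beta,z\rangle+\sum_e\kappa(f_e)$ subject to $\nabla^\top(z+f)=d$, with $z\ge0$ supported on $F$. In terms of the flows $\sqrt{c_e}z_e$ and $\sqrt{c_e}f_e$, this is a minimum cost flow problem with $O(k^2\lambda)$ edges.

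The electrical flow shows that the optimum is at most $\lambda^2/2$. So an optimal solution has $|f_e|\le1$, and hence $\sum_e\kappa(f_e)\ge\lambda^2\|f\|_2^2/2-1/8$.

The dual maximizes $\langle d,y\rangle-\sum_e\kappa^*((\nabla y)_e)$ subject to $\nabla y\le\beta$ on $F$. The conjugate satisfies $\kappa^*(t)\ge t^2/(2\lambda^2)$. Strong duality gives the stated inequality with $1/8$ in place of $1$.

Round the data to a sufficiently fine precision $(mW)^{-O(1)}$ and apply Theorem 2.2(c). Route the demand error into $f$, and shrink $y$ slightly to restore $\nabla y\le\beta$. This loses less than $7/8$. Finally, $0\le\|y\|-\|y\|^2/(2\lambda^2)+1$ gives $\|y\|\le3\lambda^2$. ∎

*Proof of Lemma 2.4.* Let $d$ be $1_u-1_v$, scaled so that $\|d\|_*=1$. Let $\bar y$ be its electrical potential, so that $\|\bar y\|=\langle d,\bar y\rangle=1$. Apply Lemma 2.3 with $\beta=1$ to get $y_1,z,f$. Put $\varphi=y_1+3\bar y$ and $F^\circ=\{e:z_e>\lambda^{-4}\}$.

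Then $\varphi/4$ is $\lambda^2$-feasible on $F$. Also $\|z\|_1\le\lambda^2/2+1\le\lambda^2$. So $|F^\circ|\le\lambda^6$, and the part of $z$ outside $F^\circ$ has $\ell_2$ norm at most $1/\lambda$. If $y$ is $\lambda$-feasible on $F^\circ$, then
$$\langle d,y\rangle=\langle z+f,\nabla y\rangle\le\|z\|_1+1+\lambda\|f\|_2\le\|z\|_1+\tfrac{\lambda^2}2\|f\|_2^2+\tfrac32\le\langle d,y_1\rangle+\tfrac52<\langle d,\varphi\rangle .$$
∎

*Proof of Lemma 2.5.* Since lengths are positive, $u$ comes no later than $v$ in the order from $t$. Any vertex that precedes $v$ in the order from $u$ also precedes it in the order from $t$. This proves the first statement.

Start with each vertex and its nearest out-neighbors. In each round, combine every list with the lists of its members and keep the best $N$ entries. All recorded distances are upper bounds. By the first statement and induction, after $i$ rounds every true member that has a shortest path of at most $2^i$ edges is present with its exact distance. So $O(\log N)$ rounds suffice. ∎

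*Proof of Lemma 3.1.* Delete edges of capacity $0$. Add a root joined to every vertex in both directions. Choose positive integer capacities for the new edges so that half-saturating all edges meets the demands. Give them cost $2mW^2+1$, so that an optimum uses them only if the original instance is infeasible. Let $\bar U$ be the largest capacity and $m'$ the number of edges.

As in [DS08], multiply the costs by $5m'^2\bar U^2$ and add independent uniform integers from $[0,4m'\bar U]$. Every optimum for the new costs is an optimum for the old ones. By the isolation lemma of [KS01], it is unique with probability at least $1/2$.

In that case, consider a feasible flow whose cost is within $1/(3\bar U)$ of optimal. It is a convex combination of integral flows with weight at least $1-1/(3\bar U)$ on the optimum. So rounding each coordinate recovers the optimum. We repeat $O(\log m)$ times and keep the cheapest feasible result.

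Replace each edge $e$, with capacity $u_e$ and cost $a_e$, by a new vertex of demand $u_e$. This vertex is entered from the tail of $e$ at cost $a_e$ and from the head of $e$ at cost $0$. The demand of the head drops by $u_e$. Put $x=u_e/2$ on both new edges, with slacks $a_e+3\mu_0/u_e$ and $3\mu_0/u_e$. For $\mu_0=\max_e|a_e|u_e$, all products lie in $[\mu_0,2\mu_0]$.

Call this pair $(x^0,s^0)$. Any feasible pair satisfies $(x-x^0)^\top(s-s^0)=0$, so $(x^0)^\top s\le x^\top s+2m\mu_0$. Since $x^0\ge1/2$, this bounds $s$ from above. The lower bound on $s$ follows from $x_e\le\bar U$. ∎

*Proof of Lemma 4.3.* Start with $T$, one arbitrary vertex, and a sample containing each vertex independently with probability $1/K$. The sum $\sum_vh_v(u)$ is the expected number of distinct vertices visited from $u$ before $C$. The first $O(K\log m)$ distinct vertices of a walk all avoid the sample with probability $m^{-k}$, for a constant $k$ as large as we like. Markov's inequality and a union bound over $u$ give the second bound in (4.1).

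Consequently, the loads $\sum_u\deg(u)h_v(u)=(\mathcal G\deg)(v)/\mathcal G(v,v)$ sum to $O(MK\log m)$. Estimate them by Theorem 2.2(a), and add to $C$ every vertex whose estimate exceeds $K^2/2$. This adds $O(M\log m/K)$ vertices. Since enlarging $C$ decreases every $h_v$, both bounds in (4.1) now hold.

The vector $\mathcal G(\cdot,v)$ is nonnegative and has $\ell_1$ norm at most $K^2\mathcal G(v,v)$. Apply the sketch of Theorem 2.2(d), with $\varepsilon=\alpha/(100K^2)$, to all columns of $\mathcal G$ at once. This takes one linear solve per row of the sketch. Decoding column $v$ gives a set between the two superlevel sets of $h_v$, and we keep the component of $v$.

It remains to deduce Theorem 4.2(a). The matrix $Q_C$ is symmetric, so it suffices to bound the $\ell_1$ norm of a column. The column of $e=(u,v)$ is $c_e^{-1/2}\nabla y$, where $y=c_e\,\mathcal G(1_v-1_u)$. The maximum principle gives $|y|\le1$ and $|y|\le h_u+h_v$, where a term is omitted if its vertex is in $C$.

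For an edge $e'=(i,j)$, let $\ell_{e'}=|y(i)|+|y(j)|+1/M$. By (4.1), $\sum_{e'}\ell_{e'}\le2K^2+1$. With $\Psi(t)=\int_0^t(|t'|+1/M)^{-1}dt'$, we have
$$\sum_{e'}\frac{(\nabla y)_{e'}^2}{\ell_{e'}}\le\langle\nabla y,\nabla\Psi(y)\rangle=c_e\bigl(\Psi(y(v))-\Psi(y(u))\bigr)\le2c_e\ln(1+M).$$
By the Cauchy-Schwarz inequality, $c_e^{-1/2}\|\nabla y\|_1=O(K\sqrt{\log m})$. ∎
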